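# On the stabilized embedding capacity of convex or concave toric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every four-dimensional convex or concave toric domain $X$, we compute the infimum of the numbers $R$ such that $X\times\mathbb C^N$ embeds symplectically into $B^4(R)\times\mathbb C^N$. This extends the theorem of McDuff–Siegel, who treated ellipsoids. The answer is determined by the circumscribed ellipsoids when $X$ is convex, and by the inscribed ellipsoids when $X$ is concave. In the convex case it is the minimum of the unstabilized answer and three times the Lagrangian capacity.

## 1 Introduction

### 1.1 Motivation

Let $\mu(z_1,z_2)=\pi(|z_1|^2,|z_2|^2)$. A region $\Omega\subset\mathbb R^2_{\ge0}$ determines a **toric domain** $X_\Omega=\mu^{-1}(\Omega)$, whose **diagonal** is $\delta_\Omega=\max\{a\mid(a,a)\in\Omega\}$. The triangle with vertices $(0,0),(a,0),(0,b)$ gives the **ellipsoid** $E(a,b)$, and $B(R)=E(R,R)$ is the **ball**.

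The **Lagrangian capacity** $c_L(X)$ of Cieliebak–Mohnke [CM] is the supremum, over Lagrangian tori $L\subset X$, of the infimum of the positive areas of discs with boundary on $L$. Pereira [Per] proved that $c_L(X_\Omega)=\delta_\Omega$ for four-dimensional convex toric domains. He also proved it for convex or concave toric domains of any dimension, assuming a virtual perturbation scheme. Faisal–Li [FL] removed this assumption.

With $c_L$ known, one wants to know which embedding problems it decides. We study the **stabilized embedding capacity**
$$c_N(X)=\inf\{R\mid X\times\mathbb C^N\text{ embeds symplectically into }B(R)\times\mathbb C^N\}.$$
Throughout, $N\ge1$, and $c_0$ denotes the corresponding unstabilized capacity. Guth [Gut] discovered that $c_N$ can be much smaller than $c_0$. After work of Hind–Kerman [HK], Hind [Hin], Cristofaro-Gardiner–Hind [CGH] and others, McDuff–Siegel computed $c_N$ for ellipsoids. Let $\tau$ be the golden ratio.

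**Theorem** ([MSi, Theorem A]). *The capacity $c_N(E(1,a))$ equals $c_0(E(1,a))$ for $1\le a\le\tau^4$, and equals $3a/(a+1)=3c_L(E(1,a))$ for $a\ge\tau^4$.*

There are also sharp results for polydisks; see [HL, Hut] for $c_0$ and [Sie] for $c_N$. For concave toric domains, $c_0$ is determined by the ECH capacities [CG], but these obstructions do not survive stabilization in general. The goal of this paper is to compute $c_N$ for all convex and all concave toric domains in $\mathbb C^2$.

### 1.2 Main results

Define $g_j$ for $j\in\mathbb Z$ by $g_{-1}=g_0=1$ and $g_{j+1}+g_{j-1}=3g_j$. These are the odd-index Fibonacci numbers $\dots,5,2,1,1,2,5,13,\dots$. Below, $E$ ranges over the ellipsoids $E(a,b)$.

**Theorem 3.7.** *If $X_\Omega$ is a convex toric domain, then*
$$c_N(X_\Omega)=\inf_{E\supset X_\Omega}c_N(E)=\min\Big\{3\delta_\Omega,\ \inf_{j\in\mathbb Z}\ \max_{x\in\Omega}\Big(\frac{g_{j-1}}{g_j}x_1+\frac{g_j}{g_{j-1}}x_2\Big)\Big\}.$$

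**Corollary 3.8.** *If $X$ is a convex toric domain, then $c_N(X)=\min\{3c_L(X),c_0(X)\}$.*

For the concave case, put
$$\mathcal R=\Big(0,\frac1{3\tau^2}\Big]\cup\Big\{\frac{g_{j-1}}{3g_j}\ \Big|\ j\in\mathbb Z\Big\}\cup\Big[\frac{\tau^2}3,1\Big).$$

**Theorem 4.5.** *If $X_\Omega$ is a concave toric domain, then*
$$c_N(X_\Omega)=\sup_{E\subset X_\Omega}c_N(E)=3\sup_{r\in\mathcal R}\ \inf_{x\in\mathbb R^2_{\ge0}\setminus\Omega}\big(rx_1+(1-r)x_2\big).$$

For example, let $\Omega$ be the polygon with vertices $(0,0),(M,0),(2,\frac12),(\frac12,2),(0,M)$, where $M\ge3$. Then $c_N=3$ for every $M$, whereas $3c_L=15/4$ and $c_0\to\infty$ as $M\to\infty$. So Corollary 3.8 fails for concave domains. For large $M$, their nearly optimal embeddings are neither products nor restrictions of Hind's ellipsoid embeddings.

The new content of Theorem 3.7 is an obstruction. An embedding with $R<3c_L(X)$ produces a monotone Lagrangian torus in $\mathbb{CP}^2\times\mathbb C^N$. The disc potential of this torus constrains $\Omega$ through its Newton polytope, as in Shelukhin–Tonkonog–Vianna [STV]. The constant terms of its powers are known by a theorem of Tonkonog [Ton]. We use Hodge theory to pass from the constant terms to the polytope.

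A link between stabilized ellipsoid embeddings and monotone tori appears in [Fai], and the triangles that we find belong to tori of Vianna [Via]. Tonkonog states his theorem for closed monotone manifolds. We explain in Proposition 2.4 why his proof covers our situation. Theorem 4.5 does not depend on this.

The new content of Theorem 4.5 is a construction. We immerse $X$ into the ball by winding its two ends around a cubic curve, using the disc bundles of Biran [Bir] and Opshtein [Ops]. We then separate the sheets in the extra factor $\mathbb C$, by a variant of an argument from [Gut].

### 1.3 Outline

In **Section 2** we fix notation and state the results that we quote. **Section 3** contains the obstruction and the computation for convex toric domains. **Section 4** contains the construction and the computation for concave toric domains.

## 2 Preliminaries

### 2.1 Toric domains

Our regions $\Omega$ are compact and contain a neighbourhood of the origin in $\mathbb R^2_{\ge0}$. The domain $X_\Omega$ is **convex** if $\{x\in\mathbb R^2\mid(|x_1|,|x_2|)\in\Omega\}$ is convex. It is **concave** if $\Omega^c=\mathbb R^2_{\ge0}\setminus\Omega$ is convex. In both cases $\Omega$ is **downward closed**: if $x\in\Omega$ and $0\le x_i'\le x_i$ for both $i$, then $x'\in\Omega$.

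We write $\mathbf 1=(1,1)$. Angles take values in $\mathbb R/\mathbb Z$, so that $\omega=\sum dx_i\wedge d\theta_i$. Lines in $\mathbb{CP}^2$ have area $3$, and the complement of a line is the interior of $B(3)$. The capacity $c_N$ is monotone under inclusion and scales linearly with $\Omega$.

### 2.2 Fibonacci triangles

Put $a_j=3g_j/g_{j-1}$ and $b_j=3g_{j-1}/g_j=a_{-j}$. The **Fibonacci triangle** $\Pi_j$ is the moment image of $E(a_j,b_j)$.

**Lemma 2.1.**

1. *The positive integer solutions of $m^2+n^2+1=3mn$ are the pairs $(g_{j-1},g_j)$.*
2. *The sequence $(a_j)$ is strictly increasing, with limits $3\tau^{-2}>1$ and $3\tau^2$.*
3. *$1/a_j+1/b_j<1$ and $1/a_j+1/b_{j+1}=1$.*

*Proof.* The substitution $(m,n)\mapsto(n,3n-m)$ and its inverse preserve the equation, and the usual descent reduces every positive solution to $(1,1)$. This proves (1) and gives $g_{j+1}g_{j-1}=g_j^2+1$. The rest follows from these two identities and the recursion. ∎

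For $0<r<1$, let $T_r=\{x\in\mathbb R^2_{\ge0}\mid rx_1+(1-r)x_2\le1\}$. These are the moment triangles of the ellipsoids with diagonal $1$.

**Theorem 2.2.**

1. ([MSch]) *$c_0(E(a_j,b_j))=3$.*
2. ([Hin]; see [MSi]) *$c_N(X_{T_r})\le3$ for every $r$.*
3. ([MSi, Theorem A]) *$c_N(X_{T_r})=3$ for $r\in\mathcal R$.*

In (3), the values $r=1/a_j$ give the outer corners of the Fibonacci staircase. The two intervals in $\mathcal R$ give the ellipsoids with axis ratio at least $3\tau^2-1=\tau^4$.

### 2.3 Disc potentials

Let $L$ be a Lagrangian torus in $Z=\mathbb{CP}^2\times\mathbb C^N$ which is **monotone**, meaning that the area of every disc is half its Maslov index. Choose a generic compatible almost complex structure $J$ which is standard outside a compact set. The **disc potential** $W_L\in\mathbb Z[H_1(L)]$ is the signed count of $J$-holomorphic discs of Maslov index $2$ whose boundary passes through a given point of $L$. Each disc is weighted by its boundary class. The count does not depend on $J$.

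We write $\operatorname{CT}$ for the constant term of a Laurent polynomial, and we put
$$f_0=y_1+y_2+\frac1{y_1y_2}.$$

**Theorem 2.3** ([Ton, Theorem 1.1]). *If $L$ is a monotone Lagrangian torus in a closed monotone symplectic manifold and $k\ge2$, then $\operatorname{CT}(W_L^k)=k!\,\langle\psi_{k-2}\,\mathrm{pt}\rangle_k$. The right-hand side is a descendant Gromov–Witten invariant of spheres of Chern number $k$, and does not depend on $L$.*

**Proposition 2.4.** *If $L\subset\mathbb{CP}^2\times\mathbb C^N$ is a monotone Lagrangian torus, then $\operatorname{CT}(W_L^k)=\operatorname{CT}(f_0^k)$ for all $k$.*

*Proof.* For $k=1$ both sides vanish, since there are no spheres of Chern number $1$. Let $L_0$ be the product of the Clifford torus with $N$ circles of area $1$. Its potential is $f_0+w_1+\dots+w_N$ by [CO], so the claim holds for $L_0$.

Divide $\mathbb C^N$ by a large integral square lattice. Then $L$ and $L_0$ embed in the closed manifold $Z'=\mathbb{CP}^2\times T^{2N}$. Discs in $Z'$ lift to $Z$, so the potentials do not change.

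In $Z'$, area and Maslov index fail to be proportional on the $2$-tori of the second factor. They remain proportional on every genus zero surface, closed or with boundary on $L$. Indeed, each boundary loop can be capped by a disc coming from $Z$, and $c_1=[\omega]$ on $\pi_2(Z')$.

These are the only surfaces that occur in the proof of Theorem 2.3. That proof stretches the neck along $L$ for spheres through a point, and evaluates the pieces in $T^*L$ by a computation which does not involve the ambient manifold. It also uses a stabilizing divisor in whose complement $L$ is exact. Such a divisor exists because $\omega$ is integral on $H_2(Z',L)$; see [AGM]. The proof therefore applies to $L$ and to $L_0$ in $Z'$, and gives $\operatorname{CT}(W_L^k)=\operatorname{CT}(W_{L_0}^k)$. ∎

### 2.4 Families of curves

Let $C$ be a smooth projective curve, possibly disconnected. We identify $H_1(C)$ with $H^1(C)$. For a holomorphic $1$-form $\alpha$ and a real class $\gamma$, put
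$$\|\alpha\|^2=\pi i\int_C\alpha\wedge\bar\alpha,\qquad\|\gamma\|=\sup_{\alpha\ne0}\frac{|\int_\gamma\alpha|}{\|\alpha\|}.$$
The second norm is a fixed multiple of the Hodge norm. We say that the annulus $\{1<|\zeta|<e^l\}$ has **length** $l$. By Laurent expansion, a holomorphic form on it with period $p$ has $\|\alpha\|^2\ge l|p|^2$, with equality for multiples of $d\zeta/\zeta$.

For smooth projective families of curves $C_t$ over the complement of a finite set in $\mathbb C$, we use the following facts.

- **(H1)** The local system $H^1(C_t;\mathbb R)$ is semisimple [Del, 4.2.6].
- **(H2)** The Hodge components of a flat homomorphism between two such local systems are flat [Del, 4.1.2].
- **(H3)** A flat class has $\|\gamma\|^2=O(\log t)$ as $t\to+\infty$ along the real axis [Sch, Theorem 6.6].

A nonzero flat class has nonzero intersection number with some other flat class. Hence (H3) also gives $\|\gamma\|^2\ge c/\log t$ for some $c>0$.

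## 3 Computations using disc potentials

### 3.1 The Laurent polynomial of a stabilized embedding

Let $f$ be a Laurent polynomial in $y_1,y_2$, with Newton polygon $\Delta_f$. Define
$$\ell_v(x)=1+\langle v,x-\mathbf 1\rangle,\qquad Q_f=\{x\in\mathbb R^2\mid\ell_v(x)\ge0\text{ for all }v\in\Delta_f\}.$$

**Proposition 3.1.** *Let $X_\Omega$ be convex with $\delta_\Omega>1$, and suppose that $X_\Omega\times\mathbb C^N$ embeds symplectically into $\mathbb{CP}^2\times\mathbb C^N$. Then there is a Laurent polynomial $f$ such that:*

1. *$\operatorname{CT}(f^k)=\operatorname{CT}(f_0^k)$ for all $k$;*
2. *$\Omega\subset Q_f$;*
3. *every exponent of $f$ other than $(1,0)$ and $(0,1)$ is of the form $-(p,q)$, with $p,q\ge0$ and $p+q=3d-1$ for an integer $d\ge1$.*

*Proof.* Let $L$ be the image of the product of $N+2$ circles of area $1$. The group $H_2(Z,L)$ is generated by the line and the images of the coordinate discs, so $L$ is monotone. The embedding provides action-angle coordinates $(p,\theta)$ in which $L=\{p=0\}$. Here $p$ ranges over the open convex set
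$$O=\operatorname{int}(\Omega\times\mathbb R^N_{\ge0})-(1,\dots,1).$$

We claim that every exponent $e$ of $W_L$ satisfies $1+\langle e,b\rangle>0$ for all $b\in O$ (compare [STV]). The segment from $0$ to $b$ can be prolonged in $O$. So there is a function $\chi$, compactly supported in $O$, with $\chi(0)=1$ and $d\chi(b)>-1$. Put $F(p)=p+\chi(p)b$ and
$$\omega'=\omega+d\big(\chi\,\langle b,d\theta\rangle\big).$$
In our coordinates, $\omega'=\sum dF_i\wedge d\theta_i$.

The eigenvalues of $DF$ are positive. Hence at each point there is a positive definite symmetric matrix $G$ with $\langle G\xi,DF\,\xi\rangle>0$ for all $\xi\ne0$. This condition is open and convex in $G$, so $G$ can be chosen smoothly. The almost complex structure sending $\xi\cdot\partial_p$ to $(G\xi)\cdot\partial_\theta$ is compatible with $\omega$ and tamed by $\omega'$. Use it over the support of $\chi$, extend it to $Z$, and perturb it slightly to a generic $J$. A $J$-holomorphic disc of Maslov index $2$ and boundary class $e$ has $\omega'$-area $1+\langle e,b\rangle$, by Stokes' theorem. This area is positive, which proves the claim.

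Write $e=(v,v')\in\mathbb Z^2\times\mathbb Z^N$. Since $O$ is unbounded above in the last $N$ directions, all entries of $v'$ are nonnegative. Let $f$ be the part of $W_L$ with $v'=0$. Then $\operatorname{CT}(f^k)=\operatorname{CT}(W_L^k)$, and (1) follows from Proposition 2.4. The claim gives (2).

A disc contributing to $f$ is homologous to a combination of the first two coordinate discs and $d$ lines. Its Maslov index is $2$, so $v_1+v_2=1-3d$ and $\ell_v(x)=3d+\langle v,x\rangle$. Evaluating at $(0,0)$, $(\delta_\Omega,0)$ and $(0,\delta_\Omega)$ gives $d\ge0$ and $v_i\ge-3d/\delta_\Omega$. If $d=0$, then $v$ is $(1,0)$ or $(0,1)$. If $d\ge1$, then $v_i\ge1-3d$ for both $i$, and hence $v_i\le0$ for both $i$. This proves (3). ∎

### 3.2 Level curves near infinity

In this subsection, $f$ is any Laurent polynomial with $0\in\operatorname{int}\Delta_f$. Put
$$A_f=2\operatorname{area}(Q_f),\qquad I_f(t)=\sum_{k\ge0}\operatorname{CT}(f^k)\,t^{-k-1},\qquad\nu=\frac{dy_1\wedge dy_2}{y_1y_2}.$$

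Compactify $\mathbb T=(\mathbb C^*)^2$ to a smooth toric surface whose fan refines the normal fan of $\Delta_f$. We call its torus fixed points **corners**. The function $f$ has a pole along every boundary curve. Near a corner, $1/f=w_1^mw_2^n$ in suitable coordinates, where $m,n\ge1$ are the two pole orders. The cone of this corner meets $Q_f-\mathbf 1$ in a triangle of area $1/(2mn)$. Therefore
$$A_f=\sum_{\text{corners}}\frac1{mn}.\tag{3.1}$$

Blow up boundary points away from the corners until $f$ becomes a morphism $S\to\mathbb{CP}^1$ whose fibre at infinity has normal crossings. The polar divisor of $\nu$ on $S$ is the strict transform of the toric boundary, and it lies in this fibre. So each smooth fibre $C_t$, $t\in\mathbb C$, carries the holomorphic form
$$\nu_t=\frac1{2\pi i}\operatorname{Res}\frac{\nu}{t-f}.$$

**Lemma 3.2.** *For large real $t$ there is a flat class $\gamma\in H_1(C_t;\mathbb Z)$ such that*
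$$\int_\gamma\nu_t=I_f(t),\qquad\|t\nu_t\|^2=A_f\log t+O(1),\qquad\|\gamma\|^{-2}=A_f\log t+O(1).$$

*Proof.* Take disjoint polydisks $\{|w_1|,|w_2|\le\rho\}$ at the corners. In such a polydisk, $C_t$ consists of $e=\gcd(m,n)$ annuli, each of length $\frac e{mn}\log t+O(1)$. Let $\gamma$ be the intersection of these annuli with $\{|w_2|=\rho\}$. It has one circle in each annulus.

We first show that $\gamma$, suitably oriented, is independent of the corner. Since $S$ is rational, $H^1(S,K_S)=0$. So every holomorphic form $\alpha$ on $C_t$ is the residue of a meromorphic $2$-form $\tilde\alpha$ with a simple pole along $C_t$ and no other poles. By the residue theorem in $w_1$, the integral of $\tilde\alpha$ over the torus $\{|w_1|=|w_2|=\rho\}$ is $\pm2\pi i\int_\gamma\alpha$. This torus is homologous in $\mathbb T$, up to sign, to $\{|y_1|=|y_2|=1\}$. A fixed homology between them misses $C_t$ for large $t$. Orient $\gamma$ so that
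$$2\pi i\int_\gamma\alpha=\int_{|y_1|=|y_2|=1}\tilde\alpha.$$
The right-hand side does not depend on the corner, and a real class is determined by its holomorphic periods. This proves the independence. Taking $\alpha=\nu_t$ gives the first formula.

At a corner, $\nu=h\,d\log w_1\wedge d\log w_2$ with $h$ holomorphic and $h(0)=\pm1$. On each annulus, with coordinate $\zeta$, we get $t\nu_t=\pm h\,d\zeta/(2\pi ie\zeta)$. So the corner contributes $\frac1{mn}\log t+O(1)$ to $\|t\nu_t\|^2$.

Near any other point of the fibre at infinity, we can write $1/f=w_1^mw_2^n$ and $\nu=h\,d\log w_1\wedge dw_2$, with $m\ge1$, $n\ge0$ and $h$ holomorphic. There $t\nu_t=\pm h\,dw_2/(2\pi im)$, which contributes $O(1)$. The second formula now follows from (3.1).

Apply the inequality for annuli from Section 2.4, and then Cauchy–Schwarz over the $e$ annuli at each corner. For every holomorphic $\alpha$ this gives
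$$\|\alpha\|^2\ge\big(A_f\log t-O(1)\big)\Big|\int_\gamma\alpha\Big|^2.$$
This is one half of the third formula. The other half follows by taking $\alpha=t\nu_t$, because $tI_f(t)=1+O(1/t)$. ∎

Let $K\subset H_1(C_t;\mathbb R)$ be the local system of flat classes on which the period of $\nu_t$ vanishes identically in $t$. Let $K^\perp$ be its orthogonal complement for the intersection form.

**Lemma 3.3.** *We have $K\cap K^\perp=0$ and $\gamma\in K^\perp$.*

*Proof.* We first show that $K$ is a Hodge substructure. By (H1) there is a flat real projection $P$ onto $K$. Its adjoint $P^*$ annihilates $\nu_t$ and $\bar\nu_t$. These classes have pure type, so each Hodge component of $P^*$ annihilates them as well. By (H2), the image of each Hodge component of $P$ is a local system. It is orthogonal to $\nu_t$ and $\bar\nu_t$, so it lies in $K_{\mathbb C}$. Thus $K_{\mathbb C}$ is the sum of these images, and is compatible with the Hodge decomposition. It follows that $H_1(C_t;\mathbb R)=K\oplus K^\perp$.

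Let $\gamma'$ be the component of $\gamma$ in $K$. The holomorphic forms in $K_{\mathbb C}$ are orthogonal to $\nu_t$ for the Hermitian product. Hence
$$\begin{aligned}\|\gamma'\|^2&\le\|\gamma\|^2-\frac{|\int_\gamma\nu_t|^2}{\|\nu_t\|^2}&&[\text{by Pythagoras' theorem}]\\&=O\big((\log t)^{-2}\big)&&[\text{by Lemma 3.2}].\end{aligned}$$
Since $\gamma'$ is flat, the lower bound following (H3) forces $\gamma'=0$. ∎

### 3.3 Comparison with the Clifford potential

For $f_0$, the curves $C_t$ form a well-known family of elliptic curves $E_t$, and $A_{f_0}=9$. The fibre at infinity has Kodaira type $I_9$. Its vanishing cycle is the class $\gamma_0$ of Lemma 3.2.

The fibre over $3$ has a single node, at $(1,1)$. Its vanishing cycle is the oval $E_t\cap\mathbb R^2_{>0}$ for $t>3$, which meets $\gamma_0$ once. By the Picard–Lefschetz formula, $\gamma_0$ and its image under the monodromy around $3$ form a basis of $H_1(E_t;\mathbb Z)$. The monodromy at infinity preserves only the line through $\gamma_0$. So the monodromy representation is irreducible over $\mathbb C$, and the orbit of $\gamma_0$ is infinite.

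**Proposition 3.4.** *Suppose that $\operatorname{CT}(f^k)=\operatorname{CT}(f_0^k)$ for all $k$. Then $0\in\operatorname{int}\Delta_f$, and $\operatorname{area}(Q_f)=9/(2\kappa)$ for a positive integer $\kappa$. If $\kappa=1$, then $\Delta_f$ is a triangle.*

*Proof.* Suppose that $0\notin\operatorname{int}\Delta_f$. Then the constant terms are those of a Laurent polynomial in one variable, so $I_f$ is algebraic by the residue theorem. But $I_f=I_{f_0}$ has infinitely many branches, because the orbit of $\gamma_0$ is infinite. This proves the first claim.

Let $U\subset\mathbb C$ be the complement of a finite set, chosen so that both families are smooth over $U$. Define
$$\iota\colon H_1(E_t;\mathbb Z)\to H_1(C_t;\mathbb Z),\qquad\iota(\sigma\gamma_0)=\sigma\gamma\quad\text{for }\sigma\in\mathbb Z[\pi_1(U)].$$
By analytic continuation of $I_f=I_{f_0}$, the classes $\sigma\gamma_0$ and $\sigma\gamma$ have the same period. So if $\sigma\gamma_0=0$, then $\sigma\gamma\in K\cap K^\perp=0$ by Lemma 3.3. Thus $\iota$ is well defined, flat and nonzero.

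The Hodge components of $\iota$ of types $(1,-1)$ and $(-1,1)$ are flat by (H2), and have nonzero kernels. By irreducibility they vanish. So $\iota$ is an injective morphism of Hodge structures, and it multiplies the intersection form by a positive integer $\kappa$. Consequently $\|\gamma\|^2=\kappa\|\gamma_0\|^2$. Lemma 3.2 then gives $A_f=9/\kappa$.

Now let $\kappa=1$. The image of $\iota$ is unimodular, so $E_t$ is a direct factor of the Jacobian of $C_t$ as a principally polarized abelian variety. The decomposition into indecomposable factors is unique, and Jacobians of connected curves are indecomposable. Hence the image of $\iota$ is the homology of a component of $C_t$ of genus one. This component is invariant under monodromy. Since $S$ is irreducible, the monodromy permutes the components transitively. So $C_t$ is connected of genus one, and $\iota$ is an isomorphism.

Let $Y$ be the relatively minimal model of $S\to\mathbb{CP}^1$. It is a rational elliptic surface, so its Picard number is $10$. Its monodromy at infinity is that of $E_t$. By Kodaira's classification, its fibre $Y_\infty$ is a multiple of a cycle of nine curves, and these are independent in $\operatorname{Pic}Y$ (see [BHPV, Chapters III and V]). Put $Y^\circ=Y\setminus Y_\infty$. Then $\operatorname{Pic}Y^\circ$ has rank $1$. Since $\mathcal O(Y^\circ)=\mathbb C[t]$, the units on $Y^\circ$ are constant.

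The form $\nu$ is holomorphic on $Y^\circ$, so it vanishes along every curve of $S$ which is contracted to a point of $Y^\circ$. No such curve meets $\mathbb T$. Therefore $\mathbb T$ is an open subset of $Y^\circ$. If $Y^\circ\setminus\mathbb T$ contains exactly $l$ irreducible curves, there is an exact sequence
$$0\to\mathcal O(\mathbb T)^*/\mathbb C^*=\mathbb Z^2\to\mathbb Z^l\to\operatorname{Pic}Y^\circ\to\operatorname{Pic}\mathbb T=0.$$
Hence $l=3$.

For each edge of $\Delta_f$, the part of $f$ supported on that edge has a zero on the corresponding toric boundary curve, away from the corners. This zero is a point of indeterminacy of $f$. Over it, $S$ contains a curve on which $f$ is nonconstant. Such a curve is not contracted in $Y$, and different edges give different curves. So $\Delta_f$ has at most three edges. ∎

**Remark 3.5.** The integer $\kappa$ cannot be dispensed with. The polynomial $y_1+y_2-(y_1^{-1}-y_2^{-1})^2$ satisfies (1) and (3) of Proposition 3.1, and has $\kappa=2$.

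### 3.4 Computations for convex toric domains

**Proposition 3.6.** *Under the hypotheses of Proposition 3.1, $\Omega\subset\Pi_j$ for some $j$.*

*Proof.* Let $f$ be as in Proposition 3.1. Since $0\in\operatorname{int}\Delta_f$, both $(1,0)$ and $(0,1)$ are exponents of $f$, and they are vertices of $\Delta_f$. Since $\operatorname{CT}(f^3)=6$, there is also an exponent with $d=1$.

If $(-1,-1)\in\Delta_f$, then $\Omega\subset\Pi_0$. Otherwise, after exchanging the coordinates if necessary, $(-2,0)$ is an exponent. If $(-4,-1)\in\Delta_f$, then $\Omega\subset\Pi_{-1}$. So assume that neither $(-1,-1)$ nor $(-4,-1)$ lies in $\Delta_f$.

Let $v=-(p,q)$ be an exponent with $q\ge1$ and $p+q=3d-1$. The triangle with vertices $(1,0)$, $(-2,0)$ and $v$ contains the points $(-z,-1)$ with
$$\frac{3d}q-2\le z\le\frac{3(d-1)}q+1.$$
One such value is $z=1+3\lfloor(d-1)/q\rfloor$. It is neither $1$ nor $4$, so $d>2q$. Thus $\ell_v(0,6)=3d-6q>0$. The remaining exponents also satisfy $\ell_v(0,6)\ge0$.

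Hence $Q_f$ contains $(0,6)$, as well as $(0,0)$ and $(1,0)$. Its area is at least $3>9/4$. By Proposition 3.4, $\kappa=1$ and $\Delta_f$ is a triangle.

Its third vertex is $-(p,q)$, with $p,q>0$ and $p+q=3d-1$. So $Q_f$ is the triangle with vertices $(0,0)$, $(3d/p,0)$ and $(0,3d/q)$. Its area is $9/2$, which gives $pq=d^2$. A common prime factor of $p$ and $q$ would divide both $d$ and $3d-1$. Therefore $p=m^2$, $q=n^2$ and $d=mn$, where $m^2+n^2+1=3mn$. By Lemma 2.1, $Q_f$ is a Fibonacci triangle. ∎

**Theorem 3.7.** *If $X_\Omega$ is a convex toric domain, then*
$$c_N(X_\Omega)=\inf_{E\supset X_\Omega}c_N(E)=\min\Big\{3\delta_\Omega,\ \inf_{j\in\mathbb Z}\ \max_{x\in\Omega}\Big(\frac{g_{j-1}}{g_j}x_1+\frac{g_j}{g_{j-1}}x_2\Big)\Big\}.$$

*Proof.* Denote the inner maximum by $R_j$. It is the least $R$ such that $\Omega\subset\frac R3\Pi_j$. Suppose that $c_N(X_\Omega)<R<3\delta_\Omega$. After rescaling by $3/R$, Proposition 3.6 applies and gives $R\ge R_j$ for some $j$.

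A supporting line of $\Omega$ at $(\delta_\Omega,\delta_\Omega)$, tilted slightly if necessary, shows that for every $\varepsilon>0$ there is an $r$ with $\Omega\subset(\delta_\Omega+\varepsilon)T_r$. Therefore
$$\begin{aligned}\min\{3\delta_\Omega,\inf\nolimits_jR_j\}&\le c_N(X_\Omega)&&[\text{by Proposition 3.6}]\\&\le\inf_{E\supset X_\Omega}c_N(E)&&[\text{by monotonicity}]\\&\le\min\{3\delta_\Omega,\inf\nolimits_jR_j\}&&[\text{by Theorem 2.2 (1), (2)}].\end{aligned}$$
∎

**Corollary 3.8.** *If $X$ is a convex toric domain, then $c_N(X)=\min\{3c_L(X),c_0(X)\}$.*

*Proof.* We have $c_N(X)\le c_0(X)\le\inf_jR_j$ by Theorem 2.2 (1), and $c_L(X)=\delta_\Omega$ by [Per]. ∎

In particular, $c_0(X)=\inf_jR_j$ whenever $c_0(X)<3c_L(X)$. So the unstabilized problem is also solved in this range.

## 4 Computations using immersions

### 4.1 From immersions to embeddings

**Lemma 4.1.** *Let $X$ be a toric domain and let $\phi\colon X\to Y$ be a symplectic immersion. Suppose that $\phi$ is injective on each level set of a smooth function $\xi$ which depends only on $\mu$. Then $X\times\mathbb C$ embeds symplectically into $Y\times\mathbb C$.*

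*Proof.* Since $X$ is compact and $\phi$ is an immersion, the set of pairs $z\ne z'$ with $\phi(z)=\phi(z')$ is compact. After rescaling $\xi$, we may assume that $|\xi(z)-\xi(z')|\ge2$ for all such pairs.

The Hamiltonian flow $\psi^t$ of $\xi$ is complete and preserves $X$. The time-one map of the Hamiltonian $\xi(z)\operatorname{Re}q$ on $X\times\mathbb C$ is
$$\Psi(z,q)=\big(\psi^{\operatorname{Re}q}(z),\ q+i\xi(z)\big).$$
It maps $X\times\{|\operatorname{Im}q|<1\}$ onto $\{(z,q)\mid|\operatorname{Im}q-\xi(z)|<1\}$, and $\phi\times\mathrm{id}$ is injective on this set. Finally, the strip $\{|\operatorname{Im}q|<1\}$ is symplectomorphic to $\mathbb C$. ∎

### 4.2 Ellipsoids at the node of a cubic

Let $\mathcal N\subset\mathbb{CP}^2$ be an irreducible nodal cubic. Choose holomorphic coordinates near its node in which $\mathcal N=\{w_1w_2=0\}$.

For every $j$ there is an irreducible curve $\Gamma_j$ of degree $g_j$ with the following properties. It meets $\mathcal N$ only at the node, where it has a single branch. Its intersection numbers with $\{w_2=0\}$ and $\{w_1=0\}$ are $g_{j+1}$ and $g_{j-1}$. In degrees $1$ and $2$, these are the tangent lines and osculating conics of the branches of $\mathcal N$. In higher degrees they are Orevkov's curves [Ore]; see [MSi, Theorem B].

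**Lemma 4.2.** *Let $j\in\mathbb Z$ and $0<\varepsilon<1/3$. There are a Kähler form $\omega$ on $\mathbb{CP}^2$ giving lines area $3$, and a symplectic embedding of $X_{(1-3\varepsilon)\Pi_j}$ under which the preimage of $\mathcal N$ is $\{z_1z_2=0\}$. The image is disjoint from a complex line transverse to $\mathcal N$.*

*Proof.* Fix such a line, and a closed coordinate ball $V$ around the node which misses it. Let $F_i$ be a homogeneous equation of $\Gamma_i$. The Newton diagram of a single branch is a segment, so $|F_i|\le\mathrm{const}\,(|w_1|^{g_{i+1}}+|w_2|^{g_{i-1}})$ on $V$. Put $\rho=|w_1|^{2a_j}+|w_2|^{2b_j}$. By Lemma 2.1 (2),
$$|F_i|^{6/g_i}\le\mathrm{const}\cdot\rho\qquad\text{for }i=j-1,\,j.$$
The curves $\Gamma_j$ and $\Gamma_{j-1}$ meet at the node with multiplicity at least $\min\{g_jg_{j-1},g_{j+1}g_{j-2}\}=g_jg_{j-1}$. By Bézout's theorem they meet nowhere else. In homogeneous coordinates $\mathbf z$, apply $\frac i{2\pi}\partial\bar\partial$ to
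$$\frac{3(1-\varepsilon)}{g_jg_{j-1}}\log\big(|F_j|^{2g_{j-1}}+|F_{j-1}|^{2g_j}\big)+3\varepsilon\log|\mathbf z|^2.$$
The result is a current of degree $3$ which is a Kähler form away from the node. On $V$ it has a potential $\varphi\le(1-\varepsilon)\log\rho+\mathrm{const}$.

The interior of $X_{(1-2\varepsilon)\Pi_j}$ is the smooth affine chart of a weighted projective plane. It is therefore equivariantly symplectomorphic to $\mathbb C^2$ with a torus-invariant Kähler potential $\psi=(1-2\varepsilon)\log(1+\rho)+O(1)$. For $0<t\le1$, put
$$\psi_t(w)=\psi\big(t^{-1/(2a_j)}w_1,\,t^{-1/(2b_j)}w_2\big)+(1-2\varepsilon)\log t.$$
Then $\psi_t=(1-2\varepsilon)\log(t+\rho)+O(1)$, uniformly in $t$. Choose a constant $c$ such that $\psi_t-c<\varphi-1$ near $\partial V$ for all $t$.

For the form defined by $\psi_t$, the ellipsoid $X_{(1-3\varepsilon)\Pi_j}$ lies in $\{\rho\le Mt\}$, with $M$ independent of $t$. If $t$ is small, then $\psi_t-c>\varphi+1$ on this set. Replacing $\varphi$ on $V$ by a regularized maximum of $\varphi$ and $\psi_t-c$ gives the required form. ∎

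Perturb the line near its three intersection points with $\mathcal N$ to a symplectic sphere $\Lambda$ which meets $\mathcal N$ $\omega$-orthogonally [Gom, Lemma 2.3]. By [McD], $\mathbb{CP}^2\setminus\Lambda$ is symplectomorphic to the interior of $B(3)$. We denote the embedding of Lemma 4.2 by
$$\phi_0\colon X_{(1-3\varepsilon)\Pi_j}\to\mathbb{CP}^2\setminus\Lambda.$$
We take $\varepsilon$ so small that $\mathbf 1$ is an interior point of $(1-3\varepsilon)\Pi_j$.

### 4.3 Winding around a smooth cubic

On $\{x_1>0,\ 0\le x_2<1\}$, introduce the coordinates
$$s=x_2,\qquad u=\frac{x_1-1}{1-x_2}.$$
The level set of $u$ through $(a,0)$ is the segment from $(a,0)$ towards $\mathbf 1$. With $\alpha_0=d\theta_2-u\,d\theta_1$, the standard symplectic form has the primitive
$$(s-1)\alpha_0=(x_1-1)\,d\theta_1+(x_2-1)\,d\theta_2.\tag{4.1}$$

**Lemma 4.3.** *Let $0<u_0<(1-3\varepsilon)a_j-1$ and $0<h<1$. For small $\eta>0$ there is a symplectic immersion*
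$$\phi_1\colon\{s\le h,\ u\ge u_0-\eta\}\to\mathbb{CP}^2\setminus\Lambda$$
*which is injective on each level set of $u$, and agrees with $\phi_0$ on $U=\{s\le h,\ |u-u_0|\le\eta\}$.*

*Proof.* For small $\eta$, a neighbourhood of $U$ lies in the domain of $\phi_0$. We identify it with its image. Smooth the node of $\mathcal N$ in a small ball disjoint from $U$ and $\Lambda$. This gives a symplectic torus $C$, Poincaré dual to $[\omega]$, whose area and self-intersection are both $9$. The annulus $A=C\cap U$ does not separate $C$. The set $C\cap\Lambda$ consists of three points outside $A$.

*Step 1: a disc bundle over $C$.* Choose a connection form $\alpha$ on the normal circle bundle of $C$ with $d\alpha=-\omega|_C$. Since $A$ does not separate, we can add a closed form so that $\alpha=\alpha_0$ over $A$. Let $\mathcal D$ be the associated disc bundle, with fibre coordinate $s\in[0,1)$ and symplectic form $d((s-1)\alpha)$.

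The symplectic neighbourhood theorem gives a symplectic embedding $\Theta$ into $\mathbb{CP}^2$ of a neighbourhood of
$$\mathcal V=\{s\le s_0\}\cup U\subset\mathcal D,$$
for some small $s_0>0$. We can arrange that $\Theta=\phi_0$ on $U$, and that $\Theta^{-1}(\Lambda)$ consists of the fibres over $C\cap\Lambda$.

Let $\lambda$ be a primitive of $\omega$ on $\mathbb{CP}^2\setminus C$. The first homology of this complement is finite. Hence $\int_D\omega-\int_{\partial D}\lambda=D\cdot C$ for every disc $D$ with boundary off $C$. Apply this to the two coordinate discs of a toric fibre in $U$. The periods of $\lambda$ on that fibre are $x_1-1$ and $x_2-1$, as in (4.1).

The circle bundle has nonzero degree, so its first real cohomology is $H^1(C;\mathbb R)$. The class of the closed form $\Theta^*\lambda-(s-1)\alpha$ therefore comes from $C$, and we have just seen that it vanishes on $A$. Represent it by a closed form $\beta$ on $C$ which vanishes near $A$ and near $C\cap\Lambda$. After adding an exact form to $\lambda$, we have
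$$\Theta^*\lambda=(s-1)\alpha+\beta\qquad\text{on }\mathcal V\setminus C.$$

The right-hand side is a primitive of the symplectic form on all of $\mathcal D\setminus C$. Its Liouville flow multiplies $1-s$ by $e^t$, and is radial wherever $\beta=0$. In particular, forward trajectories starting in $\mathcal V$ stay in $\mathcal V$ until they reach $C$, and the same holds for $U$.

Let $\Phi^t$ be the Liouville flow of $\lambda$. It is defined on $\mathbb{CP}^2\setminus C$ for all $t\le0$, because it moves away from $C$ in negative time. Each trajectory crosses $\Theta(\{s=s_0\})$ at most once. Conjugating the two flows therefore extends $\Theta|_{\mathcal V}$ to a symplectic embedding $\Theta\colon\mathcal D\to\mathbb{CP}^2$.

*Step 2: avoiding the line.* For $t\ge0$, the map $\Phi^{-t}$ sends $\mathbb{CP}^2\setminus C$ onto the complement of $\Theta(\{s\le1-e^{-t}\})$. Let $\Lambda_t$ be the union of $\Phi^{-t}(\Lambda\setminus C)$ with the three fibre discs $\{s\le1-e^{-t}\}$ over $C\cap\Lambda$. The flow is conformally symplectic, and it is radial on these fibres. So $(\Lambda_t)$ is a smooth isotopy of symplectic spheres starting at $\Lambda$. It avoids $U$, because $U$ is forward invariant and disjoint from $\Lambda$.

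Since spheres are simply connected, this isotopy is induced by a Hamiltonian isotopy supported away from $U$. Fix $t$ with $1-e^{-t}>h$, and compose $\Theta$ with the inverse of the time-$t$ map. We obtain a symplectic embedding
$$\Theta'\colon\{s\le h\}\to\mathbb{CP}^2$$
which equals $\phi_0$ on $U$. The preimage of $\Lambda$ under $\Theta'$ consists of the three fibres over $C\cap\Lambda$.

*Step 3: winding.* Since $A$ does not separate, there is a closed $1$-form $\sigma$ on $C$ which equals $d\theta_1$ on $A$ and vanishes near $C\cap\Lambda$. Define a vector field $v$ on $C$ by $\omega(v,\cdot)=\sigma$. It equals $\partial_u$ on $A$. Let $\varphi_v^t$ be its flow, and put
$$k(u,\theta_1)=\varphi_v^{u-u_0}(u_0,\theta_1),\qquad u\ge u_0-\eta.$$
The flow preserves $\sigma$, so $k^*\omega=du\wedge d\theta_1$. The map $k$ is the inclusion on $A$, and it embeds each circle $\{u=\mathrm{const}\}$. Its image avoids the zeros of $v$, and hence avoids $C\cap\Lambda$.

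Lift $k$ to the circle bundles by parallel transport in the $u$-direction. The pullback of $\alpha$ equals $\alpha_0$: both connections have the same curvature, vanish on $\partial_u$, and agree at $u=u_0$. The induced map $\tilde k$ of disc bundles is therefore a symplectic immersion. Take $\phi_1=\Theta'\circ\tilde k$. ∎

### 4.4 Computations for concave toric domains

**Proposition 4.4.** *Let $X_\Omega$ be concave. Suppose that for some $j$, neither of the segments from $\mathbf 1$ to $(a_j,0)$ and to $(0,b_j)$ is contained in $\Omega$. Then $X_\Omega\times\mathbb C$ embeds symplectically into $B(3)\times\mathbb C$.*

*Proof.* The set $\Omega^c$ is open in $\mathbb R^2_{\ge0}$. Choose $1<a<a_j$ and $1<b<b_j$, close to $a_j$ and $b_j$, such that the open segments from $\mathbf 1$ to $(a,0)$ and to $(0,b)$ contain points
$$n_1=(m_1,h_1)\in\Omega^c,\qquad n_2=(h_2,m_2)\in\Omega^c.$$
Then $0<h_i<1<m_i$. By Lemma 2.1 (3), we may assume that the moment triangle $\Pi$ of $E(a,b)$ contains $\mathbf 1$ in its interior. Take $\phi_0$ as in Section 4.2, with $a<(1-3\varepsilon)a_j$ and $b<(1-3\varepsilon)b_j$.

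Put
$$\Omega_1=\{x\in\Omega\mid x_2\le h_1,\ u(x)\ge a-1\},$$
and define $\Omega_2$ symmetrically, using $b$ and $h_2$. These sets are disjoint, since $x_1>1$ on $\Omega_1$ and $x_1<1$ on $\Omega_2$. The horizontal ray going right from $n_1$ lies in $\Omega^c$. So the frontier of $\Omega_1$ in $\Omega$ lies in $\{u=a-1,\ x_2<h_1\}$, and similarly for $\Omega_2$.

Let $\Omega_0$ be the closure of $\Omega\setminus(\Omega_1\cup\Omega_2)$. We claim that $\Omega_0\subset\Pi$. Let $x\in\Omega\setminus(\Omega_1\cup\Omega_2)$.

- If $x_2\le h_1$, then $x$ lies to the left of a point of the segment from $n_1$ to $(a,0)$.
- If $x_1\le h_2$, then $x$ lies below a point of the segment from $n_2$ to $(0,b)$.
- Otherwise $h_2<x_1<m_1$, because $\Omega$ is downward closed and $n_1\notin\Omega$. The segment from $n_1$ to $n_2$ lies in the convex set $\Omega^c$, so $x$ lies below a point of it.

All three segments lie in $\Pi$, which proves the claim.

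Apply Lemma 4.3 with $u_0=a-1$ and $h=h_1$ to obtain $\phi_1$. Apply it with the coordinates exchanged to obtain $\phi_2$. Let $\phi$ equal $\phi_i$ over $\Omega_i$. These maps agree near the frontiers, so they define a symplectic immersion $\phi\colon X_\Omega\to\mathbb{CP}^2\setminus\Lambda$.

Choose a smooth function $\chi$ which vanishes on $(-\infty,0]$ and is strictly increasing on $[0,\infty)$. Let $\xi=0$ over $\Omega_0$ and $\xi=\chi(u-a+1)$ over $\Omega_1$. Over $\Omega_2$, use the negative of the symmetric expression. Then $\xi$ is smooth, and $\phi$ is injective on each of its level sets. Lemma 4.1 finishes the proof. ∎

**Theorem 4.5.** *If $X_\Omega$ is a concave toric domain, then*
$$c_N(X_\Omega)=\sup_{E\subset X_\Omega}c_N(E)=3\sup_{r\in\mathcal R}\ \inf_{x\in\Omega^c}\big(rx_1+(1-r)x_2\big).$$

*Proof.* Denote the infimum by $[r]_\Omega$. It is the largest $\rho$ such that $\rho T_r\subset\Omega$. Hence
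$$\begin{aligned}3\sup_{r\in\mathcal R}[r]_\Omega&\le\sup_{E\subset X_\Omega}c_N(E)&&[\text{by Theorem 2.2 (3)}]\\&\le c_N(X_\Omega)&&[\text{by monotonicity}].\end{aligned}$$
By scaling, it remains to show that $c_N(X_\Omega)\le3$ if $\Omega$ contains no triangle $T_r$ with $r\in\mathcal R$.

Let $J_1$ be the set of $j$ for which $\Omega$ contains the segment from $\mathbf 1$ to $(a_j,0)$. Define $J_2$ in the same way using $(0,b_j)$. Since $\Omega$ is downward closed, $J_1$ is closed under decreasing $j$ and $J_2$ is closed under increasing $j$. By Proposition 4.4, it suffices to show that $J_1\cup J_2\ne\mathbb Z$. If the union were $\mathbb Z$, one of the following would hold.

1. There is a $j\in J_1$ with $j+1\in J_2$. By Lemma 2.1 (3), the two corresponding segments form the hypotenuse of $T_{1/a_j}$. So $T_{1/a_j}\subset\Omega$, although $1/a_j\in\mathcal R$.

2. $J_1=\mathbb Z$. Since $\Omega$ is closed, it contains the segment from $\mathbf 1$ to $(3\tau^2,0)$. Separate this segment from the convex set $\Omega^c$ by a line. Since $\Omega$ is compact, this line cuts off a triangle contained in $\Omega$. The triangle contains $\mathbf 1$ and has a vertex $(a,0)$ with $a\ge3\tau^2$. So it contains $T_{1/a}$, although $1/a\in\mathcal R$.

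3. $J_2=\mathbb Z$. This is symmetric to the previous case.

Each case contradicts the assumption on $\Omega$. ∎
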